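\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}^*}
\newcommand{\W}{\mathbf{W}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\proof}{{\bf Proof. }}
\newcommand{\eproof}{$\Box$\medskip}
\begin{document}
\title{Weyl points and the optimal decay of Wannier functions in metals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Exponentially decaying Wannier bases and tight frames are known to exist for isolated groups of bands of a periodic operator. In a metal the bands of interest are not isolated, and it has been an open question whether exponential decay can be recovered by using more Wannier functions. We show that for almost every three-dimensional crystal $-\Delta+V$ (almost every lattice, and almost every potential with respect to a natural product measure on the Fourier coefficients), every sufficiently high band touches the next one at a Weyl point. Thus only finitely many direct gaps are open, which is a stronger form of the Bethe--Sommerfeld property. It follows that above a certain energy no spectral window is contained in the span of the lattice shifts of finitely many exponentially decaying functions. Even the decay $\exp(-c|x|/\log|x|)$ is impossible. This is sharp. For every periodic elliptic operator in $\RR^n$ and every $a>1$, a window containing at most $m$ states at each quasi-momentum lies in the span of the orthonormal shifts of $m+\lfloor n/2\rfloor$ functions that decay as $\exp(-c|x|/\log^a|x|)$.
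\end{abstract}

\section{Introduction}

Wannier functions are the standard localized substitute for Bloch waves, and their usefulness depends on their decay (see \cite{MMYSV}). For an isolated group of bands the theory is well developed. Exponentially decaying orthonormal Wannier bases were constructed by W.~Kohn \cite{Kohn} in one dimension and, under time reversal symmetry, by G.~Nenciu \cite{Nenciu} for a single band and by G.~Panati \cite{Panati} for several bands in dimensions $n\le3$. P.~Kuchment \cite{Kuch} showed that when there is a topological obstruction, one keeps exponential decay by allowing more functions, which then form a tight frame. Their number was reduced in \cite{AK,CMM}, and there are now non-periodic results as well \cite{Bols}.

The periodic constructions all start from the vector bundle formed by the chosen bands. This bundle exists if the group is bounded by {\bf direct gaps}. The $j$th direct gap is said to be open if the band functions satisfy $\la_j(k)<\la_{j+1}(k)$ for all quasi-momenta $k$. In a metal the states of interest fill an energy window and need not form such a group. Following \cite{SMV}, one then looks for finitely many Wannier functions whose shifts span a space \emph{containing} these states (see also \cite{DLL}).

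The closest earlier work on this problem is due to H.~Cornean, D.~Gontier, A.~Levitt, and D.~Monaco \cite{CGLM}. Under generic assumptions on the crossings in $3D$, they represented the first $N$ bands by $N+1$ functions decaying faster than any power. They showed that $N+1$ exponentially decaying functions cannot do this if there is a Weyl point between the bands $N$ and $N+1$, and asked whether $N+2$ can.

It is natural to try adding bands until a direct gap is reached. The Bethe--Sommerfeld conjecture, proved in \cite{Skr,Parn}, says that there are finitely many gaps in the spectrum. It says nothing about direct gaps, since bands can overlap without touching. Eigenvalue crossings have codimension three \cite{vNW}, so in $3D$ one expects isolated conical crossings, the Weyl points \cite{Herring,CdV,Drouot}. This count, however, does not tell whether a given pair of bands has any. We show that typically all high pairs do. We first need two notions.

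\begin{definition}\label{D:crystal}
Fix $s>3$, $A>0$, and numbers $v^0_\nu=\overline{v^0_{-\nu}}=o(|\nu|^{-s})$, $\nu\in\ZZ^3\setminus0$. For $B\in GL(3,\RR)$, the {\bf random crystal} with the reciprocal lattice $\G^*=B\ZZ^3$ is the operator $L=-\Delta+V$ in $L^2(\RR^3)$, where
$$
V(x)=\sum_{\nu\ne0}\left(v^0_\nu+A|\nu|^{-s}g_\nu\right)e^{iB\nu\cdot x}.
$$
Here $g_{-\nu}=\overline{g_\nu}$, and otherwise the $g_\nu$ are independent and uniformly distributed in the unit disk. ``Almost every crystal'' means almost every pair $(B,g)$, with Lebesgue measure in $B$.
\end{definition}

Thus $V$ can be an arbitrarily small random perturbation of any smooth potential. We write $\G$ for the lattice of periods and $\W$ for its fundamental domain.

\begin{definition}
A function $w\in L^2(\RR^n)$ has {\bf decay of type} $a\ge0$ if, for some $c,C>0$,
$$
\|w\|_{L^2(\W+\g)}\le C\exp\left(-c|\g|/\log^a(|\g|+e)\right),\qquad\g\in\G .
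$$
\end{definition}

Type $0$ is exponential decay, and it implies type $1$. Let $H_I$ denote the spectral subspace of $L$ for a set $I\subset\RR$. Our main results are the following.

\begin{theorem}\label{T:weyl}
There is an absolute constant $s_0$ such that, if $s\ge s_0$, then for almost every crystal there is $j_0$ with the following property: for every $j\ge j_0$ there is a Weyl point between the bands $j$ and $j+1$. In particular, only finitely many direct gaps are open.
\end{theorem}

\begin{theorem}\label{T:no}
Let $s\ge s_0$ and $E_0=\max_k\la_{j_0}(k)$. For almost every crystal the following holds.
\begin{enumerate}
\item The closed span of the $\G$-shifts of finitely many functions with decay of type $1$ cannot contain $H_I$ for any non-empty open interval $I\subset(E_0,\infty)$. Neither can it contain the first $N$ bands, if $N\ge j_0$.
\item If $w$ has decay of type $1$ and belongs to $H_I$ for some bounded $I$, then $w$ lies in the first $j_0-1$ bands.
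\end{enumerate}
\end{theorem}

So the answer to the question of \cite{CGLM} is in general negative, for $N+2$ or any other finite number of functions. The exponent $1$ is the exact threshold:

\begin{theorem}\label{T:yes}
Let $L$ be a self-adjoint elliptic $\G$-periodic operator in $\RR^n$, bounded from below. Let $I$ be a compact interval that contains at most $m$ eigenvalues of each Floquet operator $L(k)$. Then for every $a>1$ there are $m+\lfloor n/2\rfloor$ functions with decay of type $a$ whose $\G$-shifts are orthonormal and span a space containing $H_I$.
\end{theorem}

Theorem \ref{T:no} does not hold for every crystal. If $V=V_1(x_1)+V_2(x_2)+V_3(x_3)$ and all gaps of the three Hill operators are open, then finitely many products of Kohn's functions serve any bounded window.

The bulk of the work is in Theorem \ref{T:weyl}. A Weyl point appears, with probability bounded from below, wherever four nearly plane waves have the same energy. The difficulty is to find many such places, well separated from all other states, at a \emph{prescribed} band number $j$. We do this by noticing that the lattice point counting function, as a function of the center and the radius of the ball, nearly solves the wave equation. The energy inequality then controls it along its own $j$th level surface, almost down to the scale of the eigenvalue spacing. Lebesgue's covering theorem produces the fourfold crossings. The division into resonant and non-resonant waves follows the usual pattern of high energy perturbation theory \cite{FKT,Karp,Parn}.

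Section \ref{S:notions} collects the necessary notions, and Section \ref{S:window} proves Theorem \ref{T:yes}. Sections \ref{S:sphere} and \ref{S:nonres} deal with lattice points and non-resonant waves. Theorems \ref{T:weyl} and \ref{T:no} are proved in Sections \ref{S:cross} and \ref{S:no}.

\section{Main notions and preliminary results}\label{S:notions}

We use the standard Floquet theory \cite{Kuch_book,Kuch}. The transform $\hat w(k,x)=\sum_\g w(x+\g)e^{-ik\cdot\g}$ identifies $L^2(\RR^n)$ with $L^2(\T,\cH)$, where $\cH=L^2(\W)$ and the torus $\T=\RR^n/\G^*$ carries the normalized measure. It decomposes $L$ into operators $L(k)$ with eigenvalues $\la_1(k)\le\la_2(k)\le\dots$. Riesz projectors of $L(k)$ depend analytically on $k$. If $f$ is in the closed span of the shifts of $w_1,\dots,w_l$, then $\hat f(k)$ is in the span of the $\hat w_i(k)$ for almost all $k$. The converse holds, and the shifts are orthonormal, if the $\hat w_i(k)$ are orthonormal for each $k$.

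For the crystal of Definition \ref{D:crystal}, $L(k)$ is unitarily equivalent to the matrix
\begin{equation}\label{E:matrix}
L(k)_{bb'}=|k+b|^2\delta_{bb'}+V_{b-b'},\qquad b,b'\in\G^*,
\end{equation}
where $V_\beta$ are the Fourier coefficients of $V$ and $V_0=0$. For $\beta=B\nu$ we write $g_\beta=g_\nu$ and $\sigma_\beta=A|\nu|^{-s}\asymp|\beta|^{-s}$. Thus $V_\beta=\sigma_\beta(g_\beta+o(1))$ as $|\beta|\to\infty$.

\begin{definition}
A point $(k_*,\la_*)$ is a {\bf Weyl point} between the bands $j$ and $j+1$ if $\la_*=\la_j(k_*)=\la_{j+1}(k_*)$ has multiplicity exactly two, and the compression of $\dot k\cdot\nabla_kL(k_*)-\dot\la$ to the eigenspace defines an isomorphism from the space of $(\dot k,\dot\la)\in\RR^4$ onto the Hermitian $2\times2$ matrices.
\end{definition}

By the implicit function theorem, having such a point is an open condition on $(B,V)$. Eigenvectors pass analytically through it from one band to the other:

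\begin{lemma}\label{L:curve}
Let $k\ne k_*$ be close to $k_*$. Then $\la_j(k)$ and $\la_{j+1}(k)$ are simple. There is a real analytic curve $k(t)$, $|t|<1$, and an analytic family $u(t)$ of eigenvectors of $L(k(t))$ that belong to the simple eigenvalue $\la_j$ for $t>0$ and to the simple eigenvalue $\la_{j+1}$ for $t<0$. The curve can be chosen to pass through $k$ at a positive $t$, or at a negative one.
\end{lemma}
\proof Let $M(k)$ be the $2\times 2$ matrix of $L(k)$ on the two bands in an analytic orthonormal frame. The map $(k,\la)\mapsto M(k)-\la$ is an analytic diffeomorphism onto a small ball of Hermitian matrices. Pull back the lines $tX$, where $X\ge0$ has rank one, and let $u(t)$ correspond to a fixed vector in $\ker X$. \eproof

For $a\ge1$ let $\cE_a$ be the Denjoy--Carleman class of smooth, possibly vector valued, functions that locally satisfy
$$
\|\partial^\alpha F\|\le C^{|\alpha|+1}\,|\alpha|!\,\log^{a|\alpha|}(|\alpha|+e).
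$$
This class contains the real analytic functions and is closed under products and under composition with real analytic maps \cite{BM}. By the Denjoy--Carleman theorem \cite[Ch.~1]{Horm}, $\cE_a$ contains partitions of unity if $a>1$, while $\cE_1$ is \emph{quasi-analytic}: a function of this class that vanishes on an open part of a connected domain vanishes identically.

A function $w$ has decay of type $a$ if and only if $\hat w\in\cE_a(\T,\cH)$. In one direction, differentiate the Fourier series. In the other, integrate by parts about $c|\g|/\log^a|\g|$ times. This is the familiar threshold of Ingham's theorem \cite{Ingham}.

\section{Wannier functions for a spectral window}\label{S:window}

{\bf Proof of Theorem \ref{T:yes}.} Let $\cH_I(k)$ be the spectral subspace of $L(k)$ for $I$, and let $l=m+\lfloor n/2\rfloor$. Given $k_0$, take a contour that surrounds $I$ and no other eigenvalues of $L(k_0)$. Its Riesz projector gives, near $k_0$, an analytic injection $\Psi(k):\CC^{m'}\to\cH$ with $m'\le m$, whose range contains $\cH_I(k)$. Cover $\T$ by the interiors of finitely many compact sets $K_\alpha$ carrying such maps $\Psi_\alpha$.

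We claim that there is a bounded surjection $T:\cH\to\CC^l$ such that $T\Psi_\alpha(k)$ is injective for all $\alpha$ and $k\in K_\alpha$. By compactness, some projector $\Pi$ of finite rank at least $l$ is injective on all these ranges. The complex lines in the ranges form families of real dimension at most $n+2m-2<2l$, and annihilating one line imposes $2l$ real conditions on a linear map from the range of $\Pi$ to $\CC^l$. So a generic such map, composed with $\Pi$, will do. (A count of this kind underlies the number of generators in \cite{AK,CMM}.)

Put $X_\alpha=T\Psi_\alpha$ and $\Phi_\alpha=\Psi_\alpha(X_\alpha^*X_\alpha)^{-1}X_\alpha^*$. Then $\Phi_\alpha(k)T\psi=\psi$ for $\psi\in\cH_I(k)$. The same is true for $\Phi'=\sum\chi_\alpha\Phi_\alpha$, where $\chi_\alpha$ is a subordinate partition of unity of class $\cE_a$. It is also true for
$$
\Phi=\Phi'+T'(1-T\Phi'),
$$
where $T'$ is a right inverse of $T$. Since $T\Phi=1$, the map $\Phi(k):\CC^l\to\cH$ is injective, and its range contains $\cH_I(k)$. The columns of $\Phi(\Phi^*\Phi)^{-1/2}$ are orthonormal and of class $\cE_a$. Their inverse Bloch--Floquet transforms are the required functions. \eproof

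\section{Lattice points near the Fermi sphere}\label{S:sphere}

In Sections \ref{S:sphere}--\ref{S:cross} the dimension is three, $j$ is large, and
$$
\rho=j^{1/3},\quad \delta=10^{-3},\quad R=\rho^{\delta/200},\quad h=\rho^{-2+\delta},\quad \ell=hR^{30}.
$$
Implicit constants may depend on $s,A,v^0$ and on a compact set containing $B$, but not on $j$ or $g$. \emph{Exponents $C$ in $\rho^C$ are absolute; in particular, they do not depend on $s$.} We take $s$ large compared with them and with $1/\delta$.

Let $\upsilon$ be the covolume of $\G^*$. Define $r_F\asymp\rho$ by $4\pi r_F^3/3=j\upsilon$, and put $\bar n=4\pi r_F^2/\upsilon$. We consider the number and the total momentum of the plane waves in a ball:
$$
N(k,r)=\#\{b\in\G^*:|k+b|\le r\},\qquad J(k,r)=\sum_{|k+b|\le r}(k+b).
$$

\begin{lemma}\label{L:wave}
There is a smooth function $\tau$ on $\T$, with $|\nabla\tau|\le1$ and $|\tau-r_F|\lesssim1$, such that every $k_0$ outside a set of measure $o(1)$ has the following properties.
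\begin{enumerate}
\item $|\nabla\tau(k_0)|\le1/2$ and $|\tau(k_0)-r_F|\le\rho^{-1+\delta}$.
\item There is a vector $J_0$ such that for all $|k-k_0|\le2\ell$ and $|t|\le2\ell$,
\begin{equation}\label{E:NJ}
\begin{split}
N(k,\tau(k_0)+t)&=j+\bar nt+O(\rho^2h),\\ J(k,\tau(k_0)+t)&=J_0+O(\rho^3h).
\end{split}
\end{equation}
\end{enumerate}
\end{lemma}
\proof Let $X$ be smooth and non-decreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. For $P(\xi)\in\{1,\xi_1/\rho,\xi_2/\rho,\xi_3/\rho\}$ and $|r-r_F|\lesssim1$ put
$$
N_P(k,r)=\sum_bP(k+b)\,X\!\left(\frac{r-|k+b|}h\right)=c_P(r)+u(k,r),
$$
where $c_P$ is the mean over $k$. Then $c_P=0$ for $P\ne1$, while $c_1(r_F)=j+O(\rho^2h)$, $c_1'=\bar n+O(\rho)$, and $c_1''=O(\rho)$.

The Fourier transform of the ball of radius $t$ is $4\pi(\sin t|\g|-t|\g|\cos t|\g|)/|\g|^3$. Hence, for $\g\in\G\setminus0$ and $t\asymp\rho$, the Fourier transform of $P1_{|\xi|\le t}$ is $\sum_\pm a_\pm(t,\g)e^{\pm it|\g|}$, where $|\partial_t^pa_\pm|\lesssim\rho^{1-p}|\g|^{-2}$. The Fourier coefficients of $u$ are obtained by integrating this against $h^{-1}X'((r-t)/h)\,dt$. One integration by parts gives
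$$
|\g||\hat u(\g,r)|+|\partial_r\hat u(\g,r)|\lesssim\rho|\g|^{-1}(1+h|\g|)^{-1}.
$$
So, with norms in $L^2(\T)$ at fixed $r$,
\begin{equation}\label{E:L2}
\|u\|\lesssim\rho,\qquad\|u_r\|^2+\|\nabla u\|^2\lesssim\rho^2/h=\rho^{4-\delta}.
\end{equation}
(The first estimate goes back to Kendall \cite{Kendall}.)

Let $\Box=\partial_r^2-\Delta_k$. Applied to one term of $N_P$, with $\xi=k+b$, it gives $(2+2\deg P)PX'/(h|\xi|)$. Thus $|\Box N_P|\lesssim\rho^{-1}\partial_rN_1$, and $\|\Box u\|\lesssim\rho$. The vector field $(u_r^2+|\nabla u|^2,-2u_r\nabla u)$ has divergence $2u_r\Box u$. Integrate it between a slice $r=\mathrm{const}$ and a graph $r=\tau(k)$, where $|\tau-r_F|\lesssim1$ and $|\nabla\tau|\le1$. By (\ref{E:L2}) we get
\begin{equation}\label{E:energy}
\int_{\T}\left(|\nabla u+u_r\nabla\tau|^2+(1-|\nabla\tau|^2)u_r^2\right)\Big|_{r=\tau(k)}dk\lesssim\rho^{4-\delta}.
\end{equation}
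The integrand is at least $(1-|\nabla\tau|)(u_r^2+|\nabla u|^2)$.

Now take a regular value $j'\in[j,j+1]$ of $N_1$. We have $|\nabla N_1|\le\partial_rN_1$ and $N_1=4\pi r^3/(3\upsilon)+O(r^2)$. So the level set $N_1=j'$ is the graph of a smooth function $\tau$ with $|\nabla\tau|\le1$ and $|\tau-r_F|\lesssim1$. For $P=1$ we have $u=j'-c_1(\tau)$ on this graph, and hence $\nabla u+u_r\nabla\tau=-c_1'\nabla\tau$. Therefore (\ref{E:energy}) gives $\int|\nabla\tau|^2\lesssim\rho^{-\delta}$. Chebyshev's inequality, applied to this bound and to the first bound in (\ref{E:L2}) at $r=r_F\pm\rho^{-1+\delta}$, proves the first claim.

Let $\Omega=\{|\nabla\tau|\le1/2\}$. Apply (\ref{E:energy}) to translates of the graph and integrate along a segment. For $|v|,|t|\le3\ell$ this yields
$$
\|u(k+v,\tau(k)+t)-u(k,\tau(k))\|_{L^2(\Omega)}\lesssim\ell\rho^{2-\delta/2}.
$$
Hence this increment is at most $\rho^2h$, simultaneously for all $P$ and all such $(v,t)\in h\ZZ^4$, outside a subset of $\Omega$ of measure $O((\ell/h)^6\rho^{-\delta})=o(1)$. This proves (\ref{E:NJ}) for the smoothed sums at the grid points. Comparing $N_1$ at $t\pm3h$, we see that the shell of half-width $2h$ at a grid point contains $O(\rho^2h)$ lattice points. The sharp cut-off at any $(v,t)$ differs from the smoothed cut-off at the nearest grid point only within such a shell, and (\ref{E:NJ}) follows. \eproof

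We also need to exclude rare directions. Write $\omega(\xi)=\xi/|\xi|$.

\begin{lemma}\label{L:flux}
For a measurable function $a:S^2\to[0,1]$,
$$
\int_{\Omega}\#\{b:\big||k+b|-\tau(k)\big|\le a(\omega(k+b))\}\,dk\lesssim\rho^2\int_{S^2}a\,d\omega .
$$
\end{lemma}
\proof Unfold the sum and the integral to an integral over $\xi=k+b\in\RR^3$. On each ray the function $r-\tau(r\omega)$ is non-decreasing, and its derivative is at least $1/2$ over $\Omega$. So the ray contributes a set of length at most $4a(\omega)$, on which $r\asymp\rho$. \eproof

\section{Non-resonant waves}\label{S:nonres}

\begin{definition}
Let $Q(\theta)=|\xi+\theta|^2-\la$. The pair $(\xi,\la)$ is {\bf non-resonant} if $r_F/2\le|\xi|\le2r_F$, $|Q(0)|\le\rho^{-0.9}$, and
$$
|Q(\theta)|\ge\rho^{0.99}|\theta|^{-5/2}\quad\mbox{for }\theta\in\G^*,\ 0<|\theta|\le\rho^{0.6}.
$$
\end{definition}

For given $(k,\la)$ we call $b\in\G^*$ non-resonant if $(k+b,\la)$ is. Two such points are more than $\rho^{0.6}$ apart. The corresponding vectors $k+b$ lie within $\rho^{-1}$ of a sphere of radius $\asymp\rho$. By the formula for the circumradius of a triangle,
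\begin{equation}\label{E:line}
\mbox{each of three such points is}\gtrsim\rho^{0.2}\mbox{ away from the line of the other two.}
\end{equation}

Let $\Theta=\{B\nu:\nu\in\ZZ^3,\ |\nu|\le\rho^{0.55}\}$. We look for a vector $\phi$ supported in $\Theta$ and a number $f=f(\xi,\la)$ such that
\begin{equation}\label{E:dress}
\phi(0)=1,\qquad Q\phi+V*\phi=fe_0+z,\qquad z=0\mbox{ on }\Theta .
\end{equation}
Here $e_b$ is the standard basis of $\ell^2(\G^*)$. Note that $\phi$ and $f$ involve only the coefficients $V_\beta$ with $|\beta|\lesssim\rho^{0.55}$.

\begin{lemma}\label{L:dress}
For a non-resonant pair, (\ref{E:dress}) has a unique solution, and
$$
\|\phi-e_0\|_{\ell^1}\lesssim\rho^{-0.96},\qquad\|z\|_{\ell^1}\lesssim\rho^{-0.54s},\qquad f=Q(0)+O(\rho^{-1.9}),
$$
$$
\sum_{\theta\ne0}|\phi(\theta)|^2(1+|\theta|^2)\lesssim\rho^{-1.9}.
$$
This remains true, with holomorphic dependence, if the values of $Q$ are changed by complex numbers of size $O(\rho^{-5})$. For real $Q$ and a real variation $\dot Q$,
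\begin{equation}\label{E:HF}
\dot f=\sum_\theta|\phi(\theta)|^2\dot Q(\theta).
\end{equation}
\end{lemma}
\proof On $\Theta'=\Theta\setminus0$ we have $|Q|\ge\rho^{-0.4}$. Let $\theta,\theta+\zeta\in\Theta'$ and $0<|\zeta|\le\rho^{0.1}$. Then
$$
|Q(\theta+\zeta)-Q(\theta)|=|Q(\zeta)-Q(0)+2\theta\cdot\zeta|\gtrsim\rho^{0.74},
$$
so $|Q(\theta)Q(\theta+\zeta)|\ge\rho^{0.3}$. Longer steps $\zeta$ are controlled by the decay of $V_\zeta$. Therefore $K=|Q|^{-1/2}(V*)|Q|^{-1/2}$ has norm $O(\rho^{-0.15})$ on $\ell^1(\Theta')$. With $S=Q/|Q|$, the solution is
$$
\phi=e_0-|Q|^{-1/2}\sum_{p\ge0}(-S^{-1}K)^pS^{-1}|Q|^{-1/2}(V_\theta)_{\theta\in\Theta'},
$$
and $\|\phi\|_{\ell^1}\lesssim1$. The terms with $p\ge10s$ contribute $O(\rho^{-s})$. Any other term reaches $|\theta|\ge r$ only if one of its steps has length $\gtrsim r$. Hence
$$
\sum_{|\theta|\ge r}|\phi(\theta)|\lesssim\rho\,r^{3-s}\qquad\mbox{for }1\le r\lesssim\rho^{0.55}.
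$$
This gives the bound on $z$ and shows that the range $|\theta|>\rho^{0.01}$ contributes $O(\rho^{-10})$ to all remaining estimates.

For $0<|\theta|\le\rho^{0.01}$ we have $|Q(\theta)|\gtrsim\rho^{0.965}$ and $\phi(\theta)=-(V*\phi)(\theta)/Q(\theta)$. This proves both bounds on $\phi$. Substituting once more, we find $\phi(\theta)=-V_\theta/Q(\theta)$ up to $O(\rho^{-1.9})$ in $\ell^1$. So
$$
f=Q(0)-\sum_{0<|\theta|\le\rho^{0.01}}|V_\theta|^2/Q(\theta)+O(\rho^{-1.9}).
$$
The sum is $O(\rho^{-1.9})$, as one sees by pairing $\pm\theta$ and using $Q(\theta)+Q(-\theta)=2Q(0)+2|\theta|^2$. All these estimates survive the stated changes of $Q$. Finally, differentiating $f=(Q\phi+V*\phi,\phi)$ and using $\dot\phi(0)=0$ gives (\ref{E:HF}). \eproof

We write $f_b(k,\la)=f(k+b,\la)$. By (\ref{E:HF}), $f_b$ is strictly decreasing in $\la$, and its gradient is $O(\rho)$. Its zero is the energy of the wave $e^{i(k+b)\cdot x}$, corrected by the potential. The next lemma says that these energies are in general position. It is the only place where the lattice has to be typical.

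\begin{lemma}\label{L:general}
There is an absolute constant $C_0\ge1$ such that for every $g$ and almost every $B$ the following holds for all large $j$. Let $f_b(k,\la)=0$ for four distinct non-resonant points $b_1,\dots,b_4$. Then the Jacobi matrix of $(f_{b_1},\dots,f_{b_4})$ with respect to $(k,\la)$ has an inverse of norm at most $\rho^{C_0}$, and $|f_b(k,\la)|\ge\rho^{-C_0}$ for every other non-resonant $b$.
\end{lemma}
\proof Let $B$ range over a compact set. Fix $p\in\{4,5\}$ points $b_a=B\nu_a$, translated so that $\nu_1=0$. There are $O(\rho^{12})$ choices of the $\nu_a$ to consider. The numbers $f_{b_a}$ depend only on the quadratic polynomial
$$
q(\nu)=|k+B\nu|^2-\la ,
$$
which varies in a ten-dimensional space. Its quadratic part is $G=B^TB$, and its affine part determines $(k,\la)$. Cover the set of $q$ for which all $p$ points are non-resonant by $O(\rho^C)$ cubes of side $\rho^{-10}$ centered in this set, and let $Z$ be the union of the doubled cubes. Lemma \ref{L:dress} applies on $Z$. By Cauchy's estimates, the first two derivatives of the $f_{b_a}$ are $O(\rho^C)$ there.

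For each $a$, cover the other points by two pairs. By (\ref{E:line}), for each pair there is an affine function with unit gradient that vanishes on the pair and is $\gtrsim\rho^{0.2}$ at $\nu_a$. The normalized product $q_a$ of the two functions satisfies $q_a(\nu_{a'})=\delta_{aa'}$, and its first and second derivatives at these points are $O(\rho^{0.6})$. By (\ref{E:HF}), the derivative of $f_{b_{a'}}$ in the direction $q_a$ is $\delta_{aa'}+O(\rho^{-1.3})$. Fubini's theorem in each cube now gives, for any $\epsilon>0$,
\begin{equation}\label{E:vol}
\mathrm{vol}\{q\in Z:\max_a|f_{b_a}|\le\epsilon\}\lesssim\rho^C\epsilon^p .
\end{equation}

Let $\epsilon<1$. Suppose that, for some $G$, five non-resonant points have $|f_{b_a}|\le\epsilon/2$ at some $(k,\la)$. Then the section of the set (\ref{E:vol}) at this $G$ has four-dimensional volume $\gtrsim\rho^{-C}\epsilon^4$. So these $G$ have measure $O(\rho^C\epsilon)$.

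Suppose instead that four points have $f_{b_a}=0$, and the Jacobi matrix has a singular value at most $\epsilon^{1/2}$. Then the section contains a box with three sides $\rho^{-C}\epsilon$ and one side $\rho^{-C}\epsilon^{1/2}$ in the variables $(k,\la)$. So these $G$ have measure $O(\rho^C\epsilon^{1/2})$.

Take for $\epsilon$ a sufficiently large absolute power of $1/\rho$. The measures are then summable over the $\nu_a$ and over $j$, and the Borel--Cantelli lemma finishes the proof. \eproof

\section{Crossings at a prescribed band number}\label{S:cross}

In this section $B$ is fixed. We call the coefficients $V_\beta$ with $|\beta|\le\rho^{0.6}$ {\bf low}, and the others {\bf high}. The conclusion of Lemma \ref{L:general} for a given $j$ involves only the low coefficients. We fix them and assume that this conclusion holds.

For a finite set $\cC\subset\G^*$, let $L^\circ(k)$ be the restriction of the matrix (\ref{E:matrix}) to $\G^*\setminus\cC$.

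\begin{proposition}\label{P:four}
Let $\cF\subset\G^*\setminus0$ consist of at most $\rho^{1/4}$ vectors of length at most $4r_F$. There are a finite set $\cC$, a point $(k_*,\la_*)$, an integer $n^\circ$, and $\iota\in\{1,2,3\}$, all independent of the high coefficients, with the following properties.
\begin{enumerate}
\item No difference of two points of $\cC$ belongs to $\cF$.
\item For $(k,\la)$ within distance $h$ of $(k_*,\la_*)$, all points of $\cC$ are non-resonant. The operator $L^\circ(k)-\la$ has $n^\circ$ negative eigenvalues and an inverse of norm at most $\rho$.
\item At $(k_*,\la_*)$, exactly four of the numbers $f_b$, $b\in\cC$, vanish, and exactly $j-n^\circ-\iota$ of them are negative.
\end{enumerate}
\end{proposition}
\proof \emph{Step 1: the choice of $\cC$.} For a point $k_0$ put $\la_0=\tau(k_0)^2$, $D_b=\big||k_0+b|^2-\la_0\big|$, $\omega_b=\omega(k_0+b)$, and
$$
\cC=\{b:D_b\le R\rho\ell\},
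$$
$$
\cR=\{b\notin\cC:\ D_b(1+\rho|\omega_b\cdot\theta|)\le R^5\mbox{ for some }\theta\in\G^*,\ 0<|\theta|\le R\}.
$$
Let $\mathcal D\subset S^2$ be the union of the belts
$$
\big|2\omega\cdot\theta+|\theta|^2/r_F\big|\le\rho^{-2\delta}|\theta|^{-5/2},\qquad\theta\in\G^*,\ 0<|\theta|\le\rho^{0.6},
$$
and of the belts $\big|2\omega\cdot\beta+|\beta|^2/r_F\big|\le\rho^{-1/2}$, $\beta\in\cF$. Its area is $O(\rho^{-2\delta})$.

By Lemma \ref{L:flux}, the integral over $k_0\in\Omega$ of the number of $b\in\cC$ with $\omega_b\in\mathcal D$ is $O(\rho^{2-2\delta}R\ell)=o(1)$. The integral of $|\cR|$ is $O(R^8\log\rho)$. So we can fix $k_0$ as in Lemma \ref{L:wave} such that $|\cR|\le R^9$ and $\omega_b\notin\mathcal D$ for all $b\in\cC$.

For $b\in\cC$ and $\xi=k_0+b$ we have $\big|1/|\xi|-1/r_F\big|\lesssim\rho^{-3+\delta}$. Therefore
$$
\big|2\xi\cdot\theta+|\theta|^2\big|\gtrsim\rho^{1-2\delta}|\theta|^{-5/2},\qquad\big|2\xi\cdot\beta+|\beta|^2\big|\gtrsim\rho^{1/2}
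$$
for the same $\theta$ and $\beta$. The second bound proves claim 1. The first shows that all points of $\cC$ are non-resonant throughout the box
\begin{equation}\label{E:box}
|k-k_0|\le2\ell,\qquad|\la-\la_0|\le\rho\ell .
\end{equation}
For $b\notin\cC$, the number $|k+b|^2-\la$ has constant sign on this box, and its modulus is $\asymp D_b\ge1/\rho$.

\emph{Step 2: moving the other eigenvalues away.} Truncate the potential to the coefficients with $|\beta|\le R$, and denote the resulting matrices by $\tilde L$. The error has norm $O(R^{3-s})=O(\rho^{-10})$.

Let $\cO=\G^*\setminus(\cC\cup\cR)$. If $b,b+\theta\in\cO$ and $0<|\theta|\le R$, then $D_bD_{b+\theta}\gtrsim R^2$. To see this, assume $D_b\le D_{b+\theta}$ and $D_b<R$. Since $b\notin\cR$, we have $\rho|\omega_b\cdot\theta|\ge R^4-1$. Hence $D_{b+\theta}\gtrsim1+\rho|\omega_b\cdot\theta|$, and $D_bD_{b+\theta}\gtrsim R^5$.

Thus, on the box (\ref{E:box}), the restriction of $\tilde L(k)-\la$ to $\cO$ has the form $D^{1/2}(S+K)D^{1/2}$. Here $D$ and $S$ are the modulus and the sign of its diagonal, $\|K\|\lesssim1/R$, and $K$ connects only points at distance at most $R$. This restriction is therefore invertible and has as many negative eigenvalues as its diagonal. By interlacing, the number of negative eigenvalues of $\tilde L^\circ(k)-\la$ is
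\begin{equation}\label{E:ncirc}
\#\{b\notin\cC:|k_0+b|^2<\la_0\}+O(R^9).
\end{equation}

Let $Y$ be the set of points of $\G^*\setminus\cC$ within distance $R^2$ of $\cR$, so that $|Y|\lesssim R^{15}$. Suppose that $\la$ is an eigenvalue of $\tilde L^\circ(k)$, with $(k,\la)$ in the box. Express the part of a unit eigenvector on $\cO$ through its part on $\cR$ by the Neumann series for $(S+K)^{-1}$. This shows that its norm outside $Y$ is $O(\rho^{-\infty})$. So $\la$ is within $\rho^{-10}$ of an eigenvalue of the restriction $\tilde L_Y(k)$.

Since $|\cR|\le R^9$, there is a unit vector $e$ with $|e\cdot\omega_b|\ge R^{-9}/10$ for all $b\in\cR$. Then $|e\cdot(k+b)|\gtrsim\rho R^{-9}$ on $Y$, and points of $Y$ with opposite signs of $e\cdot(k+b)$ are not coupled. So $\tilde L_Y(k_0+te)$ is a direct sum of two matrices whose eigenvalues are monotone in $t\in[0,\ell]$, with speed $\gtrsim\rho R^{-9}$. The set of $t$ for which one of them is within $2\rho hR^2$ of $\la_0$ has measure $O(hR^{26})=o(\ell)$. Hence there is $k_1$ with $|k_1-k_0|\le\ell$ such that $\tilde L^\circ(k_1)$ has no spectrum within $\rho hR^2$ of $\la_0$.

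Eigenvalues of size $O(\rho^2)$ are Lipschitz in $k$ with constant $O(\rho)$. It follows that for
\begin{equation}\label{E:box1}
|k-k_1|\le hR,\qquad|\la-\la_0|\le\rho hR,
\end{equation}
and for any high coefficients, $L^\circ(k)-\la$ has an inverse of norm at most $\rho$. It has a fixed number $n^\circ$ of negative eigenvalues, which satisfies (\ref{E:ncirc}).

\emph{Step 3: a fourfold crossing.} On $\cC$ we have $f_b=|k+b|^2-\la+O(\rho^{-1.9})$. By (\ref{E:NJ}), only $O(\rho^2h)$ points of $\cC$ have $\big||k+b|^2-\la\big|\le\rho h$. Also $R^9\le\rho^2h$. So (\ref{E:NJ}) and (\ref{E:ncirc}) give, on (\ref{E:box1}),
$$
n^\circ+\#\{b\in\cC:f_b(k,\la)<0\}=j+\bar n(\sqrt\la-\sqrt{\la_0})+O(\rho^2h).
$$
For a large constant $c_0$, the left side is less than $j$ at $\la=\la_0-c_0\rho h$ and greater than $j$ at $\la=\la_0+c_0\rho h$.

Consider the closed cube with center $k_1$ and side $hR/2$. To each $E\subset\cC$ with $|E|=j-n^\circ$ we assign a \emph{cell}. It consists of the points $k$ of the cube such that, for some $\la$ with $|\la-\la_0|\le c_0\rho h$,
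$$
f_b(k,\la)\le0\mbox{ on }E,\qquad f_b(k,\la)\ge0\mbox{ on }\cC\setminus E .
$$
The cells are closed and cover the cube.

Put $E'=E\cup\{b\notin\cC:|k_0+b|^2<\la_0\}$. For $k$ in the cell, $E'$ differs from $\{b:|k+b|^2\le\la\}$ by $O(\rho^2h)$ points, all with $|k+b|\asymp\rho$. By (\ref{E:NJ}),
$$
\sum_{b\in E'}(k+b)=J_0+O(\rho^3h).
$$
Since $|E'|\asymp\rho^3$, the cell has diameter $O(h)$. In particular, it does not meet two opposite faces of the cube.

Lebesgue's covering theorem \cite[Ch.~IV]{HW} states that any finite closed cover of a three-dimensional cube with this property has a point $k_*$ common to four of its sets. As the $f_b$ are strictly decreasing in $\la$, the four sets $E$ correspond to the same value $\la_*$. Let $p$ of the numbers $f_b(k_*,\la_*)$ vanish, and let $j-n^\circ-\iota$ of them be negative. Then $\binom p\iota\ge4$, so $p\ge4$ and $0<\iota<p$. By Lemma \ref{L:general}, $p=4$. \eproof

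We now let the high coefficients act. Let $b_1,\dots,b_4$ be the four points found above, and put $\beta_{aa'}=b_a-b_{a'}$. These vectors are longer than $\rho^{0.6}$.

\begin{proposition}\label{P:weyl}
There is an event that depends only on the variables $g_{\beta_{aa'}}$ and has probability at least $c>0$, with $c$ independent of $j$, on which $L$ has a Weyl point between the bands $j$ and $j+1$.
\end{proposition}
\proof \emph{Step 1: reduction to a $4\times4$ matrix.} We work within distance $\rho^{-C_0-10}$ of $(k_*,\la_*)$. For $b\in\cC$, let $\phi_b$ and $z_b$ be the vectors of (\ref{E:dress}) for $\xi=k+b$, translated by $b$. The $\phi_b$ have disjoint supports. Replace the basis vectors $e_b$, $b\in\cC$, by $\phi_b$, and take the Schur complement of $L^\circ(k)-\la$ in the form of $L(k)-\la$.

The result is a Hermitian matrix indexed by $\cC$. Up to $O(\rho^{1-1.08s})$, which accounts for the $z_b$, its diagonal entries are $f_b$ and its other entries are
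$$
(V*\phi_{b'},\phi_b)=V_{b-b'}+O(\rho^{-0.96}\sigma_{b-b'}).
$$
Here we used that $|V_{\beta+\theta-\theta'}|\lesssim\sigma_\beta$ for $|\beta|>\rho^{0.6}$ and $\theta,\theta'\in\Theta$.

The off-diagonal entries are $O(\rho^{-0.6s})$, and $|\cC|\lesssim\rho^3$. At the points of $\cC$ other than the $b_a$ we have $|f_b|\ge\rho^{-C_0}/2$. Eliminating these points changes the remaining entries by $O(\rho^{C-1.2s})$. Since $\sigma_{\beta_{aa'}}\gtrsim\rho^{-s}$, we arrive at a Hermitian $4\times4$ matrix $F(k,\la)$ with
\begin{equation}\label{E:F}
F_{aa}=f_{b_a}+O(\rho^{-1.05s}),\qquad F_{aa'}=\sigma_{aa'}(g_{aa'}+o(1)),\quad a\ne a'.
\end{equation}
We abbreviate $\sigma_{aa'}=\sigma_{\beta_{aa'}}$ and $g_{aa'}=g_{\beta_{aa'}}$. The kernels of $F$ and $L(k)-\la$ have the same dimension. If $F$ has $n_-$ negative eigenvalues, then $L(k)$ has $j-\iota+n_-$ eigenvalues below $\la$.

The entries of $F$ extend holomorphically to the complex ball of the same radius, and (\ref{E:F}) remains valid there. Cauchy's estimates and Lemma \ref{L:general} show that $t_a=F_{aa}$ can be used as real coordinates in place of $(k,\la)$, ranging over a ball $|t|\le\rho^{-C}$. In these coordinates $|\nabla_tF_{aa'}|\lesssim\rho^C\sigma_{aa'}$ for $a\ne a'$.

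\emph{Step 2: scaling.} Number the points so that $|\beta_{12}||\beta_{34}|$ is the smallest of the three products of this kind. By Ptolemy's inequality the other two are comparable. Hence
$$
\vartheta:=\frac{\sigma_{13}\sigma_{24}}{\sigma_{14}\sigma_{23}}\asymp1,\qquad\sigma_{14}\sigma_{23}\lesssim\sigma_{12}\sigma_{34}.
$$
By (\ref{E:line}), the six variables $g_{aa'}$, $a<a'$, are independent unless the points form a parallelogram. The sides $\beta,\beta'$ of such a parallelogram satisfy $\beta\cdot\beta'=O(\rho^{-0.9})$, so its diagonals give the largest product. In this case we number the points so that the only relations are $g_{12}=g_{34}$ and $g_{13}=g_{24}$.

Choose $\alpha_a>0$ and $\varepsilon>0$ such that
$$
\alpha_1\alpha_2\sigma_{12}=\alpha_3\alpha_4\sigma_{34}=2,\qquad\alpha_1\alpha_3\sigma_{13}=\alpha_2\alpha_3\sigma_{23}=\alpha_1\alpha_4\sigma_{14}=\varepsilon .
$$
Then $\alpha_2\alpha_4\sigma_{24}=\varepsilon\vartheta$ and $\varepsilon\lesssim1$. We have $2\alpha_1^{-2}=\sigma_{12}\sigma_{13}/\sigma_{23}$, and the triangle inequality gives $\sigma_{23}\gtrsim\min(\sigma_{12},\sigma_{13})$. So $\alpha_1^{-2}\lesssim\rho^{-0.6s}$, and the same argument applies to each $\alpha_a$.

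Replace $F_{aa'}$ by $\alpha_a\alpha_{a'}F_{aa'}$, and use the new diagonal entries $T_a=\alpha_a^2t_a$ as coordinates. Any fixed bounded set of $T$ lies in the coordinate ball. On such a set the errors $o(1)$ in (\ref{E:F}) are small together with their $T$-derivatives.

\emph{Step 3: the crossing.} Choose real $x_0,y_0$ with $x_0^2=y_0^2=1/(2\vartheta)$, exactly $\iota-1$ of which are negative. Put
$$
\mu=\frac{1+\vartheta x_0y_0+2i}{2x_0},\qquad\mu'=\frac{1+\vartheta x_0y_0-2i}{2y_0},
$$
$$
\Psi(x,y)=1+\vartheta xy-\mu x-\mu'y .
$$
Then $\Psi(x_0,y_0)=0$. At this point $x_0\Psi_x$ and $y_0\Psi_y$ equal $(\vartheta x_0y_0-1)/2\mp i$. Since $\vartheta x_0y_0=\pm1/2$, this is a non-degenerate zero of the map $\Psi:\RR^2\to\CC$, uniformly in $\vartheta$.

For a small constant $\eta>0$, consider the event that
$$
g_{12},\ g_{34},\ g_{13},\ g_{24},\ g_{23},\ g_{14}\quad\mbox{are within }\eta^2\mbox{ of}\quad\tfrac12,\ \tfrac12,\ \eta,\ \eta,\ \eta\mu,\ \eta\mu',
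$$
respectively. Its probability is at least $\eta^{24}$, in the parallelogram case as well.

Put $x=1/T_2$ and $y=1/T_4$. For $(x,y)$ near $(x_0,y_0)$, eliminate the indices $2$ and $4$. The remaining $2\times2$ matrix $\Sigma$ satisfies
$$
\Sigma_{11}=T_1-x+O(\eta),\qquad\Sigma_{33}=T_3-y+O(\eta),\qquad\frac{\Sigma_{13}}{\varepsilon\eta}=\Psi(x,y)+O(\eta),
$$
with errors in the $C^1$ norm. If $\eta$ is small enough, $\Sigma$ has a zero at which its differential is an isomorphism.

At this zero $\dim\ker F=2$ and $n_-=\iota-1$. So $\la$ is a double eigenvalue of $L(k)$ with exactly $j-1$ eigenvalues below it. Finally, $\Sigma=\Xi^*(L(k)-\la)\Xi$ for an analytic family of injections $\Xi:\CC^2\to\ell^2(\G^*)$ whose range at the zero is the eigenspace. The differential of $\Sigma$ there is thus the compression of the differential of $L(k)-\la$. We have found a Weyl point. \eproof

{\bf Proof of Theorem \ref{T:weyl}.} Fix $B$, a large $j$, and low coefficients for which the conclusion of Lemma \ref{L:general} holds. Apply Proposition \ref{P:four} successively $\lfloor\rho^{1/4}/12\rfloor$ times, each time taking for $\cF$ all differences within the quadruples already found. The corresponding events of Proposition \ref{P:weyl} involve disjoint sets of high coefficients, so they are independent. The conditional probability of having no Weyl point between the bands $j$ and $j+1$ is therefore $O(\exp(-c'j^{1/12}))$ with $c'>0$.

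This bound is summable. So, for every $B$, almost surely there are only finitely many $j$ for which the conclusion of Lemma \ref{L:general} holds and there is no Weyl point. By that lemma and Fubini's theorem, for almost every $(B,g)$ its conclusion holds for all large $j$. \eproof

\section{Absence of exponentially decaying Wannier functions}\label{S:no}

To continue a relation along a band, we need to know that crossings do not cut the band into pieces. This follows from a standard non-crossing argument (cf. \cite{vNW,Uhl}). Call $k$ rational if $B^{-1}k\in\mathbb Q^3$.

\begin{lemma}\label{L:connected}
For every $B$, almost surely all eigenvalues are simple on all segments with rational endpoints. In particular, each of the open sets $U_j=\{k:\la_j(k)\mbox{ is simple}\}$ is dense and connected.
\end{lemma}
\proof Fix a segment. Suppose that, for some $k$ on it and some continuous $V$, the eigenvalue $\la_j$ has multiplicity $r\ge2$ and eigenprojector $P$. Let $Y$ run over the real trigonometric polynomials with zero mean.

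The operators $PYP$ span a space of dimension at least two modulo scalars. Otherwise they would all be diagonal in one orthonormal basis $\psi_1,\dots,\psi_r$. Then $\psi_1\overline{\psi_2}\equiv0$, which contradicts unique continuation.

Consider, near $(k,V)$, the $r\times r$ matrix that represents this group of eigenvalues. By the above, two real components of its traceless part have independent derivatives along some $Y_1,Y_2$. By the implicit function theorem, the nearby potentials for which $\la_j$ has multiplicity $r$ at a nearby point of the segment meet each plane parallel to $Y_1,Y_2$ in a subset of a curve. So they have probability zero. Countably many such neighborhoods cover all pairs $(k,V)$ with given $j$ and $r$, and there are countably many segments. \eproof

Assume from now on the conclusions of Theorem \ref{T:weyl} and Lemma \ref{L:connected}. Let $p_j(k)$, $k\in U_j$, be the $j$th eigenprojector in $\cH$. The use of analytic continuation at a Weyl point in the next lemma goes back to \cite[Appendix A]{CGLM}.

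\begin{lemma}\label{L:spread}
Let $T(k)$ be a function of class $\cE_1$ on $\T$, whose values are bounded operators on $\cH$ or bounded functionals. If $Tp_j=0$ on a non-empty open subset of $U_j$ for one $j\ge j_0$, then $Tp_j=0$ on $U_j$ for all $j\ge j_0$.
\end{lemma}
\proof The function $Tp_j$ is of class $\cE_1$ on the connected set $U_j$, so it vanishes there. Take a Weyl point between the bands $j$ and $j+1$ and a curve from Lemma \ref{L:curve}. The function $T(k(t))u(t)$ is of class $\cE_1$ and vanishes for $t>0$, hence also for $t<0$. Thus $Tp_{j+1}=0$ on a punctured neighborhood of $k_*$. In the same way one passes from $j$ to $j-1$ if $j>j_0$. \eproof

{\bf Proof of Theorem \ref{T:no}.} We start with the second claim. Let $T(k)=(\,\cdot\,,\hat w(k))$. Since $I$ is bounded, $Tp_j=0$ for large $j$. By Lemma \ref{L:spread}, this holds for all $j\ge j_0$.

For the first claim, let $w_1,\dots,w_l$ have decay of type $1$, and let $r$ be the largest dimension of the span of the $\hat w_i(k)$. Choose $r$ of these vectors that are independent at some point, and form from them a map $\Phi(k):\CC^r\to\cH$. Put
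$$
d(k)=\det\Phi^*\Phi,\qquad T(k)=d(k)-\Phi\,\mathrm{adj}(\Phi^*\Phi)\,\Phi^* ,
$$
where $\mathrm{adj}$ is the adjugate matrix. Both functions are of class $\cE_1$. By quasi-analyticity, the open set $\{d\ne0\}$ is dense. On this set, $\ker T(k)$ is exactly the span of all the $\hat w_i(k)$.

By Theorem \ref{T:weyl}, the spectrum contains $(E_0,\infty)$. So a non-empty open interval $I\subset(E_0,\infty)$ contains $\la_j(k)$ for some $j\ge j_0$ and all $k$ in a non-empty open subset of $U_j$. If the closed span of the shifts contains $H_I$, then $Tp_j=0$ on this subset. If it contains the first $N\ge j_0$ bands, then $Tp_N=0$.

In either case, Lemma \ref{L:spread} gives $Tp_j=0$ for all $j\ge j_0$. At a rational $k$ with $d(k)\ne0$, the $r$-dimensional space $\ker T(k)$ then contains infinitely many orthogonal eigenvectors. This is a contradiction. \eproof

\section{Conclusion}
\begin{enumerate}
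\item In almost every three-dimensional crystal, all bands from some point on are joined into a single chain by Weyl points. The constructions of exponentially decaying Wannier bases and tight frames for isolated groups of bands thus apply to only finitely many bands.

\item For spectral windows above these bands, the possible decay is $\exp(-c|x|/\log^a|x|)$ precisely for $a>1$. Every such $a$ is attained by $m+1$ functions with orthonormal shifts. The value $a=1$ cannot be attained by any finite number of functions, whether or not they are orthogonal.

\item The proof gives no explicit value of $j_0$, and it uses potentials of high but finite smoothness. It does not cover a prescribed lattice, such as the cubic one, or crystals with point symmetries. We do not know whether \emph{every} smooth periodic potential in $\RR^3$ has only finitely many open direct gaps.
\end{enumerate}

\end{document}
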